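\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,total={6.5in,8.8in},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=black]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\gh}{\mathcal{G}}
\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Th}{\mathcal{T}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\tw}{\mathbin{\widetilde{\times}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Buildings and classification for quasi-reductive Tate groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

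\begin{abstract}
Let $k$ be an algebraically closed field of characteristic exponent $p$ and $G$ a connected ind-affine group over $k$, perfect if $p>1$, which has a pro-algebraic subgroup of finite rank with ind-projective quotient. We prove that $G(k)$ carries a Tits system whose Bruhat cells are affine spaces, and we attach to $G$ a Cartan matrix $(a_{st})$ over $\ZZ[1/p]$. The finite Cartan matrices which occur are exactly those with $|a_{st}|\geq|a_{ts}|_p$ for $s\neq t$. The matrix determines the flag variety up to universal homeomorphism, unless $p>1$ and it has an affine component; this exception is forced by the loop groups of Bruhat--Tits theory. In characteristic zero one obtains an intrinsic characterization of Kac--Moody flag varieties.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Three large classes of groups in algebraic geometry carry a Tits system: connected linear algebraic groups, by A. Borel and C. Chevalley; reductive groups over a discretely valued field, by F. Bruhat and J. Tits \cite{BT72}, \cite{BT84}; and Kac--Moody groups, cf. \cite{Ti89}, \cite{Ma89}, \cite{Ku02}. In all three the flag variety is a union of projective varieties. For the first class this is the starting point, from which the roots and the Weyl group are extracted. For the other two the combinatorics is built first, from a local field or a Lie algebra. J. Lourenço \cite{Lou22} carried Bruhat--Tits theory over to quasi-reductive groups, using the classification of B. Conrad, O. Gabber and G. Prasad. Generalizing a theorem of T. Richarz \cite{Ri16}, he deduced the following, cf. \cite[th. 1.3]{Lou22}: the affine Grassmannian of a smooth affine group $\gh$ over a complete discrete valuation ring with perfect residue field is ind-projective exactly when $\gh^0$ is a parahoric model of a quasi-reductive group. Thus every loop group with an ind-projective Grassmannian has a building. We show that ind-projectivity produces a building for any group, with no local field in sight, and we classify the resulting flag varieties outside the affine type in positive characteristic.

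Here are the groups in question. Let $k$ be algebraically closed of characteristic exponent $p$. We work with reduced schemes if $p=1$ and with perfect schemes if $p>1$, so as to include Witt vector loop groups \cite{Zhu17}, \cite{BS17}. A \emph{pro-algebraic group} will mean the limit $H$ of a sequence $\dots\to H_2\to H_1$ of surjections of connected linear algebraic groups with connected unipotent kernels. A \emph{Tate group} is a group ind-scheme $G$, union of affine schemes, having a closed pro-algebraic subgroup $H$ such that $G\to G/H$ is an $H$-torsor over an ind-variety. In view of Lourenço's theorem, we call $G$ \emph{quasi-reductive} if $H$ can be chosen with $G/H$ ind-projective. This is a variant of the polarizable Tate groups of S. Raskin \cite[7.17]{Ra20}, for which we know of no earlier structure theory. Let $B\subset H$ be the preimage of a Borel subgroup of $H_1$, $T\subset B$ a maximal torus, $N$ its normalizer in $G(k)$, and $X=G/B$ the \emph{flag variety}.

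\begin{thm}\label{A}
Let $G$ be a connected quasi-reductive Tate group. Then $B(k)$ and $N$ form a Tits system in $G(k)$. If $(W,\Sigma)$ is its Coxeter system, then $BwB/B$ is an affine space of dimension $\ell(w)$, and the panels of the building are projective lines. Each $s\in\Sigma$ acts on $T$ as the reflection defined by a root $\alpha_s$ and a coroot $\alpha_s^\vee$. Put $a_{st}=\langle\alpha_t,\alpha_s^\vee\rangle\in\ZZ[1/p]$. For $s\neq t$ the product $a_{st}a_{ts}$ is $0$, $1$, $2$, $3$ or at least $4$, and $st$ has order $2$, $3$, $4$, $6$ or $\infty$ accordingly.
\end{thm}

The proof uses no classification, and it is the same in all characteristics. As in finite dimension, we reduce to the centralizers of singular tori. But $X$ has no open cell and, for $p>1$, $G$ has no Lie algebra. We use instead the intersection theory of ruled surfaces mapping to $X$.

We call $A=(a_{st})$ the \emph{Cartan matrix} of $G$. It is well defined up to conjugation by diagonal matrices of powers of $p$. Let $|\cdot|_p$ denote the $p$-adic absolute value if $p>1$, and the trivial one if $p=1$.

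\begin{thm}\label{B}
A finite square matrix $A$ over $\ZZ[1/p]$ is the Cartan matrix of a connected quasi-reductive Tate group if and only if $a_{ss}=2$ for all $s$ and
\begin{equation}\label{star}
a_{st}\leq 0,\qquad |a_{st}|\geq |a_{ts}|_p\qquad\text{for all }s\neq t.
\end{equation}
\end{thm}

For integral matrices, \eqref{star} is the definition of a generalized Cartan matrix. For $p>1$ it also allows non-integral products $a_{st}a_{ts}$, so the class is strictly larger than that of perfected Kac--Moody groups.

We say that $A$ \emph{has an affine component} if there is a non-zero finitely supported family $c_t\geq0$ with $\sum_t a_{st}c_t=0$ for all $s$. Its support is then a union of connected components of affine type, in the sense of \cite[th. 4.3]{Kac90}. By an \emph{isomorphism} of flag varieties we mean a type-preserving isomorphism of buildings which comes from an isomorphism of perfect ind-schemes if $p>1$, and of seminormalizations if $p=1$.

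\begin{thm}\label{C}
Let $G$ and $G'$ be connected quasi-reductive Tate groups with the same Cartan matrix $A$. If $p=1$, or if $A$ has no affine component, then their flag varieties are isomorphic.
\end{thm}

In characteristic zero, $X$ is therefore a Kac--Moody flag variety (an increasing union of such if $\Sigma$ is infinite). In positive characteristic the hypothesis on $A$ cannot be dropped, since an affine flag variety depends on a local field. The theorem says that this dependence occurs in no other type. For instance, Kac--Moody flag varieties of indefinite type have no Witt vector counterpart. We do not classify the flag varieties of affine type when $p>1$, but see cor. \ref{last}.

The closest earlier results are finite-dimensional. K. Coulembier and G. Williamson \cite{CW22} classified perfect reductive groups by root data over $\ZZ[1/p]$. G. Occhetta, L. E. Solá Conde, K. Watanabe and J. Wiśniewski \cite{OSWW17} characterized complex flag manifolds by their $\PP^1$-fibrations; we owe to them the idea of comparing Bott--Samelson varieties one $\PP^1$-bundle at a time. We combine it with a weight estimate of the kind used by C. Teleman \cite{Te00}. The groups of th. \ref{B} come from an infinite version of the twisting procedure of R. Steinberg \cite{St59}, which J.-Y. Hée \cite{He90} adapted to Kac--Moody groups.

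\subsection*{Leitfaden}
In \S\ref{s2} we collect the elementary properties of Tate groups and study centralizers of tori. Th. \ref{A} is proved in \S\ref{s3}, and ths. \ref{B} and \ref{C} in \S\ref{s4}. In \S\ref{s5} we return to Kac--Moody groups and affine Grassmannians.

\subsection*{Notation}
Varieties may be reducible, and fixed loci and fibre products are given their reduced structure. If $p>1$, varieties and algebraic groups are perfections of ordinary ones, called their models. An action of an algebraic group on a variety has an equivariant model: take the sheaf of algebras generated by the translates of the structure sheaf of any model. Tangent weights, degrees and intersection numbers are computed on models, and a change of model multiplies them by powers of $p$. We write $e$ for the base point of $X$, $U$ for the unipotent radical of $B$, and $Y^S$ for the fixed locus of a group $S$ in $Y$.

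\section{Preliminaries on Tate groups}\label{s2}
In this section and the next, $G$ is a connected quasi-reductive Tate group. We set up the basic constructions and draw the consequences of the ind-affineness of $G$.

\subsection{}\label{basic}
The flag variety is a bundle over $G/H$ with fibre $H/B$, so it is ind-projective. Every closed subvariety $Y\subset X$ lies in a $B$-stable one, on which $B=T\ltimes U$ acts through an algebraic quotient. The standard facts on connected solvable groups \cite{Bo91} therefore apply: orbits are affine, and non-empty projective stable subvarieties have fixed points. Applied to a Hilbert scheme, the latter shows that every projective curve in $X$ degenerates to an effective $B$-stable $1$-cycle. A connected solvable closed subgroup scheme $B_1\supset B$ equals $B$, because $B_1/B$ is both affine and projective. In particular, all choices of $B$ are conjugate.

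The preimage $\widetilde Y\subset G$ of $Y$ is an affine scheme. It is a Zariski locally trivial $B$-torsor over $Y$, since $U$ is a countable successive extension of copies of $\GG_a$. Given a morphism $f:Y\to X$ and a $B$-variety $Z$, we put $Y\tw Z=f^*G\times^BZ$, a bundle over $Y$ with fibre $Z$. An equivariant map $Z\to X$ induces a multiplication map $m:Y\tw Z\to X$, whose image we denote by $YZ$.

\begin{lem}\label{nilp}
Let $f:C\to X$ be a non-constant map from an irreducible projective curve. Then the $B$-torsor $f^*G$ has no reduction to a closed subgroup $S\times U'$, with $S$ a torus and $U'$ pro-unipotent.
\end{lem}

\begin{proof}
Since $f$ is finite, such a reduction $E$ would be affine. Let $\mathfrak a\subset\oh(E)$ be the ideal of one fibre. Invariants of a torus separate disjoint closed stable subsets, so $\mathfrak a^S\neq0$. Then $\mathfrak a^S$ contains a non-zero $U'$-invariant. This is a non-zero regular function on $C$ vanishing at a point, which is absurd.
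\end{proof}

\subsection{}
For a subtorus $S\subset T$, let $G_S$ be the identity component of its centralizer, and $X_S$ the connected component of $e$ in $X^S$.

\begin{lem}\label{cent}
\begin{enumerate}
\item $G_S$ is a quasi-reductive Tate group with Borel subgroup $B^S$ and flag variety $X_S$.
\item The set $X^T$ is discrete, $N\cap B$ is normal in $N$, and $W:=N/(N\cap B)$ acts simply transitively on $X^T$. Distinct points of $X^T$ lie in distinct $B$-orbits.
\item Every connected component of $X^S$ has the form $G_Sg_0$, where $g_0\in X^T$ has stabilizer $B^S$ in $G_S$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $Y\subset X_S$ be a connected closed subvariety containing $e$, and $\gamma$ a section of $\widetilde Y$ over an affine open $V$. The maps $z\mapsto\gamma(v)^{-1}z\gamma(v)$ form a family of homomorphisms $S\to B$. Their composites with $B\to T$ do not depend on $\gamma$. By rigidity of tori and connectedness of $Y$, they all equal the inclusion. As $S$ has no higher cohomology, we can correct $\gamma$ by a map $V\to U$, one subquotient $\GG_a$ at a time, until it centralizes $S$. So $G_S\to X_S$ is a $B^S$-torsor. The group $B^S$ is pro-algebraic, because centralizers of tori are connected and compatible with surjections.

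(2) We have $N\cap B=B^T=T\times U^T$, so $X_T$ contains no curve by (1) and lem. \ref{nilp}. If $T$ fixes $gB$, then $g^{-1}Tg$ is a maximal torus of $B$, hence conjugate to $T$ in $B$. Thus $X^T=Ne$, and this set is discrete. The connected group $B^T$ acts trivially on it, so it is normal in $N$. If $x$ and $bx$ lie in $X^T$ with $b\in B$, conjugacy of maximal tori in the stabilizer of $x$ allows us to take $b\in B^T$, whence $bx=x$.

(3) The component contains a $B^S$-fixed point $g_0=nB$ with $n\in N$, so it equals $nX_{n^{-1}Sn}=G_Sg_0$. The stabilizer $nB^{n^{-1}Sn}n^{-1}$ is connected solvable and contains $B^S$, so it equals $B^S$ by \ref{basic}.
\end{proof}

We identify $W$ with $X^T$. We write $O_w=Bw$, denote its closure by $X_w$, and put $\ell(w)=\dim O_w$. The analogue $W_S$ of $W$ for $G_S$ is a subgroup of $W$.

\subsection{}\label{num}
A \emph{numerical class} on $X$ is an element of $\varprojlim_Y N^1(Y)_\QQ$, where $Y$ runs through the closed subvarieties. These spaces have finite dimension, so the limit has the same image in $N^1(Y)_\QQ$ as $N^1(Y')_\QQ$ for a large $Y'$. Hence, for every $Y$, some numerical class is ample on $Y$. As $G$ is connected, a curve and its translates have the same degree for every class.

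A character $\chi$ of $T$ defines a line bundle $L_\chi=G\times^B\chi$, whose weight at $w$ is $w\chi$. We extend the notation linearly to $\chi\in X^*(T)_\QQ$. A \emph{$T$-curve} is a map $f:\PP^1\to X$ which is equivariant for an action of $T$ on $\PP^1$ fixing $0$ and $\infty$. If $\theta$ is the tangent weight at $0$, the weights of a linearized line bundle $L$ on $\PP^1$ satisfy
\begin{equation}\label{deg}
L_0-L_\infty=(\deg L)\,\theta .
\end{equation}
Any two points of $X^T$ are joined by a chain of $T$-curves: degenerate under $T$ a connected curve passing through both.

\section{Schubert curves, roots and buildings}\label{s3}
We now prove th. \ref{A}. We first obtain the minimal parabolic subgroups from the $B$-stable curves, then treat the centralizers of subtori of codimension one, and finally pass to the general case.

\subsection{}
The first step is to show that stable curves come from subgroups.

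\begin{propn}\label{curve}
The only $U$-fixed point of $X$ is $e$. If $C$ is a $B$-stable irreducible closed curve, then $\widetilde C$ is a subgroup of $G$, and it acts on $C\cong\PP^1$ through a surjection onto $\PGL_2$.
\end{propn}

\begin{proof}
Suppose first that $e\in C$. The inverse of $\widetilde C$ is the preimage of a $B$-stable irreducible closed subvariety $C'\ni e$. By local triviality, $\dim C$ is the codimension of $B$ in $\widetilde C$, and likewise for $C'$. So $C'$ is a curve. The torus $T$ acts non-trivially on $C$ and $C'$, so their normalizations $D$ and $D'$ are projective lines. Fix models of both.

Let $E$ be the normalization of $\widetilde C$. The maps $g\mapsto gB$ and $g\mapsto g^{-1}B$ lift to $\pi:E\to D$ and $\pi':E\to D'$, which are torsors for the right and the left action of $B$. A component of the preimage of $B$ in $E$ is both a fibre $\pi^{-1}(o)$ and a fibre $\pi'^{-1}(o')$. Hence $\pi'^*(o')=q\,\pi^*(o)$ as divisors, for a rational number $q>0$.

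The ruled surface $D\tw D'$ has the sections $\sigma_0=\{[g,\pi'(g)]\}$ and $\sigma_1=\{[g,o']\}$, and $\sigma_0\cdot\sigma_1=q$. The map $m$ contracts $\sigma_0$, sends $\sigma_1$ onto $C$, and sends each fibre $F$ onto a translate of $C'$. Let $L$ be ample on $CC'\cup C'C$, with degrees $d$ and $d'$ on $D$ and $D'$. Then $m^*L\equiv d'(\sigma_0-(\sigma_0^2)F)$, and therefore
\[
d=d'(q-\sigma_0^2),\qquad (m^*L)^2=-d'^2\sigma_0^2 .
\]
If $CC'$ is a surface, it follows that $d>qd'$. Symmetrically, if $C'C$ is a surface, then $d'>d/q$. So one of the two is an irreducible curve. It contains $C$ and $C'$, whence $C=C'=CC$, and $\widetilde C$ is a group. It acts transitively on $C$, so $C\cong\PP^1$ and its image is $\PGL_2$.

In general $C$ contains a $B$-fixed point $nB$. By \ref{basic}, $n$ normalizes $B$, and right translation by $n^{-1}$ brings us back to the first case. So $U$ acts non-trivially on every $B$-stable curve, and $X^U$ is discrete. By a theorem of G. Horrocks \cite{Ho69}, the fixed locus of a connected unipotent group in a connected complete variety is connected. Thus $X^U=\{e\}$, and $e\in C$.
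\end{proof}

Let $P=\widetilde C$. Its quotient by the subgroup of elements of $U$ acting trivially on $C$ is reductive of semisimple rank one, with maximal torus $T$. Hence $C^T=\{e,s\}$ for an involution $s\in W$, which acts on $T$ as the reflection given by the root $\alpha_s$ and the coroot $\alpha_s^\vee$ of that quotient. We write $C_s$ and $P_s$ for $C$ and $P$, and $\Sigma$ for the set of these involutions. We choose the model of $C_s$ whose tangent weight at $e$ is $-\alpha_s$, so that $L_\chi\cdot C_s=-\langle\chi,\alpha_s^\vee\rangle$. The translates of $C_s$ partition $X$; we call them the \emph{$s$-lines}. By \ref{basic}, every curve in $X$ is numerically equivalent to a non-negative combination of the $C_s$.

\begin{lem}\label{neg}
We have $a_{st}\leq0$ for $s\neq t$.
\end{lem}

\begin{proof}
The section $\sigma=C_s\tw e$ of the ruled surface $M=C_s\tw C_t$ has normal bundle $L_{-\alpha_t}$, so $\sigma^2=a_{st}$. Sending $z\in M$ to the $s$-line through $m(z)$ defines a morphism to a Chow variety which contracts $\sigma$. If $\sigma^2>0$, it is constant by the Hodge index theorem. Then $C_t\subset m(M)\subset C_s$.
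\end{proof}

\subsection{}
The next result replaces the classification of groups of semisimple rank one.

\begin{propn}\label{rankone}
Suppose that a subtorus $S\subset T$ of codimension one is central in $G$. Then $|\Sigma|\leq2$, and if $\Sigma=\{s,t\}$ then $\alpha_t$ is a negative multiple of $\alpha_s$. The group $W$ is freely generated by the involutions in $\Sigma$. We have $X=\bigcup_wO_w$, and $X_w=P_{s_1}\cdots P_{s_n}/B$ for every reduced word $w=s_1\cdots s_n$.
\end{propn}

\begin{proof}
The torus $S$ acts trivially on $X$, so all $\alpha_s$ are multiples of a generator $\alpha$ of $X^*(T/S)$. The first assertion follows from lem. \ref{neg}. Choose a numerical class $L$ which is positive on the $C_s$, hence on all curves.

\emph{The $P_s$ generate $G(k)$.} Call two points equivalent if they are joined by a chain of lines. Every point lies on a $T$-curve, so by \ref{num} it suffices to show that all points of a non-constant $T$-curve $f$ are equivalent. We have $\deg f^*L_\alpha\neq0$, for otherwise $f^*G$ would reduce to $S\times U$, against lem. \ref{nilp}. Hence $n:=\deg f^*L_{-\alpha_s}>0$ for some $s\in\Sigma$. Indeed, if $|\Sigma|=2$ the two roots have opposite signs, and if $|\Sigma|=1$ the class of $f$ is a positive multiple of $C_s$.

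The section $\sigma=\PP^1\tw e$ of $\PP^1\tw C_s$ has self-intersection $n$. The sections of minimal self-intersection form a point or a projective line, so one of them, say $\sigma'$, is $T$-stable. As $\sigma'^2\leq0$, we have $\sigma\equiv\sigma'+cF$ with $F$ a fibre and $c\geq n/2$. Thus $f'=m\circ\sigma'$ is a $T$-curve for the same action on $\PP^1$, each $f'(z)$ lies on the $s$-line through $f(z)$, and
\[
0\leq\deg f'^*L\leq\deg f^*L-\tfrac n2\,L\cdot C_s .
\]
We repeat this as long as the curve is not constant. If $x=f(0)$ and $y=f(\infty)$, then by \eqref{deg} all the numbers $n$ which arise lie in the finite set of ratios $(\pm x\alpha_s\pm y\alpha_s)/\theta$. So the process stops, at a constant map. This proves the claim.

\emph{If $w=s_1\cdots s_n$ is alternating, then $\ell(w)=n$.} We have $\ell(w)\leq n$, since $O_w\subset P_{s_1}\cdots P_{s_n}/B$. Put $w_i=s_1\cdots s_i$, $B_i=w_iBw_i^{-1}$ and $D=\bigcap_{i=0}^nB_i$. For groups $H'\subset H''$ containing $T$, with $H''/H'$ of finite dimension, let $\delta(H'':H')$ be the number of tangent weights at the origin of $H''/H'$ which are positive multiples of $\alpha_{s_1}$. It is additive in towers. The group $P=w_{i-1}P_{s_i}w_{i-1}^{-1}$ contains $B_{i-1}$ and $B_i$. The tangent weights of $P/B_{i-1}$ and $P/B_i$ are $-\beta_i$ and $\beta_i$, where $\beta_i=w_{i-1}\alpha_{s_i}$ is a positive multiple of $\alpha_{s_1}$. Hence $\delta(B_{i-1}:D)=\delta(B_i:D)+1$, and
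\[
\ell(w)\geq\delta(B:B\cap B_n)\geq\delta(B:D)-\delta(B_n:D)=n .
\]

It follows that $\Sigma$ generates its subgroup freely and that $X_w=P_{s_1}\cdots P_{s_n}/B$. Let $ws$ be alternating too, and let $Q$ be the identity component of the stabilizer in $B$ of the line $wC_s$. Any element fixing a point of the line stabilizes the line. Since $\ell(ws)=\ell(w)+1$, the group $Q\supset T$ fixes $w$ and is transitive on the rest of the line. So $BwC_s=O_w\cup O_{ws}$. By the first step, $X$ is the union of the $O_w$ with $w\in\langle\Sigma\rangle$, and $W=\langle\Sigma\rangle$ by lem. \ref{cent}(2).
\end{proof}

\subsection{}
We return to an arbitrary $G$. Prop. \ref{rankone} applies to $G_S$ for every $S$ of codimension one, and we write $\Sigma_S\subset W_S$ for its set of simple reflections. Each $s\in\Sigma$ belongs to $\Sigma_S$ for $S=(\ker\alpha_s)^0$, with the same curve $C_s$.

\begin{propn}\label{bruhat}
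We have $X=\bigsqcup_{w\in W}O_w$. For $w\in W$ and $s\in\Sigma$, the connected stabilizer of $wC_s$ in $B$ fixes one of the points $w$, $ws$ and is transitive on the rest of this line. In particular $BwC_s=O_w\cup O_{ws}$ and $\ell(ws)=\ell(w)\pm1$.
\end{propn}

\begin{proof}
Suppose that some $B$-orbit has no $T$-fixed point, and let $O$ be one of minimal dimension. Let $Z$ be a normal equivariant model of the normalization of $\overline O$. As $O$ is affine of positive dimension, $Z\setminus O$ contains a prime divisor $D$. By minimality every orbit in $D$ contains a $T$-fixed point, and there are finitely many such points. So $D$ has a dense orbit, containing a $T$-fixed point $y$. Both $Z$ and $D$ are smooth at $y$, and near $y$ the complement of $D$ is $O$.

Let $S$ be a subtorus of codimension one acting trivially on the normal line to $D$ at $y$. Then $Z^S$ is smooth at $y$ and not tangent to $D$, so its component through $y$ meets $O$. Thus $O$ meets $X^S$. By lem. \ref{cent}(3) and prop. \ref{rankone}, every $B^S$-orbit in $X^S$ contains a $T$-fixed point. This is a contradiction.

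Let $Q$ be the connected stabilizer of $wC_s$. By the first part, the stabilizer of any point of the line contains a maximal torus of $B$. This torus lies in $Q$, where it is conjugate to $T$. So every $Q$-orbit in the line contains $w$ or $ws$. Since $Q$ has a fixed point, the result follows.
\end{proof}

It remains to see that $\Sigma$ generates $W$. For this we use the weights of an ample class. Some care is needed, because the class need not be linearizable on non-normal subvarieties.

\begin{lem}\label{lambda}
For every numerical class $L$ there is a unique function $\lambda:W\to X^*(T)_\QQ$ with $\lambda(e)=0$ and $\lambda(f(0))-\lambda(f(\infty))=(\deg f^*L)\theta$ for all $T$-curves $f$. It satisfies $\lambda(wv)=\lambda(w)+w\lambda(v)$.
\end{lem}

\begin{proof}
Uniqueness follows from \ref{num}. Let $Z$ be the normalization of an irreducible $B$-stable closed subvariety. By prop. \ref{curve} and Horrocks' theorem, it has a single point above $e$. As $Z$ is normal, a multiple of $L$ is represented on it by a $T$-linearized line bundle, which we normalize to have weight zero at that point. Dividing by the multiple, we obtain a weight function $\lambda_Z$ on $Z^T$. By \eqref{deg} it depends only on $L$.

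Define $\lambda(w)$ as the value at $w$ of this function for the normalization of $X_w$. If $y\in Z^T$ lies above $w$, then the normalization of $\overline{By}$ maps equivariantly both to $Z$ and to the normalization of $X_w$. Hence $\lambda_Z(y)=\lambda(w)$. Every $T$-curve $f$ lifts to the normalization of the closure of $Bf(\PP^1)$, so \eqref{deg} gives the required property. Finally, $v\mapsto w^{-1}(\lambda(wv)-\lambda(w))$ has the same property, since degrees are invariant under translation.
\end{proof}

Thus $w*a=\lambda(w)+wa$ is an affine action of $W$ on $X^*(T)_\QQ$. For $r\in\Sigma_S$, with curve $C_r\subset X_S$, put
\[
h_r(a)=(L+L_a)\cdot C_r=L\cdot C_r-\langle a,\alpha_r^\vee\rangle .
\]
As $\lambda(r)=(L\cdot C_r)\alpha_r$, we have $r*a=a+h_r(a)\alpha_r$.

\begin{lem}\label{sign}
Let $S$ have codimension one, $r\in\Sigma_S$ and $g\in W$. Then $\ell(rg)\neq\ell(g)$, and $h_r(\lambda(g))$ has the sign of $\ell(rg)-\ell(g)$ whenever $L$ is ample on a large enough subvariety. If $B^S$ does not fix $g$, this sign is negative for some $r\in\Sigma_S$.
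\end{lem}

\begin{proof}
Write $g=wg_0$ with $w\in W_S$ and $g_0$ as in lem. \ref{cent}(3). If $rw$ is shorter than $w$ in $W_S$, then $rg$ lies in the closure of $B^Sg$ by prop. \ref{rankone}, so $\ell(rg)<\ell(g)$. Otherwise $\ell(rg)>\ell(g)$ by symmetry. This gives the first and the last assertion.

For each $r'\in\Sigma_S$, the $T$-curve $C_{r'}g_0$ joins $g_0$ to $r'g_0$, whence $h_{r'}(\lambda(g_0))=L\cdot(C_{r'}g_0)>0$. So $W_S$ acts on the line $\lambda(g_0)+\QQ\alpha_r$ as a reflection group, and $\lambda(g_0)$ lies in the open half-line or interval where all $h_{r'}$ are positive, which is its fundamental chamber. Therefore $h_r(w*\lambda(g_0))$ is positive if $rw$ is longer than $w$, and negative otherwise.
\end{proof}

\begin{proof}[Proof of th. \ref{A}]
Let $g\neq1$ in $W$. It is not fixed by $B$. Every algebraic quotient of $B$ is generated by the images of the $B^S$ with $S$ of codimension one, so some $B^S$ moves $g$. Choose $r\in\Sigma_S$ with $\ell(rg)<\ell(g)$, and write $C_r\equiv\sum n_sC_s$ with $s\in\Sigma$ and $n_s\geq0$. For $L$ ample on a large subvariety,
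\[
\sum n_s\,h_s(\lambda(g))=h_r(\lambda(g))<0 .
\]
By lem. \ref{sign}, $\ell(sg)<\ell(g)$ for some $s\in\Sigma$. By induction, $\Sigma$ generates $W$.

Prop. \ref{bruhat} gives $G(k)=BNB$ and $wBs\subset BwB\cup BwsB$, and $sBs\neq B$ because $B$ moves the point $s$. These are the remaining axioms of a Tits system. If $ws$ has greater Coxeter length than $w$, then $BwBsB=BwsB$, so $\ell(ws)=\ell(w)+1$ by prop. \ref{bruhat}. Hence $\ell$ is the Coxeter length. Being a $U$-orbit, $O_w$ is an affine space.

If $st$ has finite order, then $P_s$ and $P_t$ generate a group scheme $P$ with $P/B$ projective. Its reductive quotient has maximal torus $T$, Weyl group $\langle s,t\rangle$ and simple roots $\alpha_s,\alpha_t$, which gives the stated values of $a_{st}a_{ts}$. Suppose that $st$ has infinite order. Let $r_1,r_2,\dots$ be alternately $s$ and $t$, and put $x_n=h_{r_{n+1}}(\lambda(r_n\cdots r_1))$. Then $x_{n+1}+x_{n-1}=-a_{r_nr_{n+1}}x_n$, and so
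\[
x_{n+2}+x_{n-2}=(a_{st}a_{ts}-2)\,x_n .
\]
By lem. \ref{sign}, this recurrence has arbitrarily long positive solutions. This forces $a_{st}a_{ts}\geq4$.
\end{proof}

For $J\subset\Sigma$, the parabolic subgroup $P_J$ is the preimage of $\bigcup_{w\in W_J}X_w$. It is again a connected quasi-reductive Tate group, with Cartan matrix $(a_{st})_{s,t\in J}$.

\section{Flag varieties attached to Cartan matrices}\label{s4}
This section contains the proofs of ths. \ref{B} and \ref{C}. Both rest on the Bott--Samelson varieties
\[
Z_\bw=P_{s_1}\times^B\dots\times^BP_{s_n}/B\xrightarrow{\ m\ }X,
\]
where $\bw=(s_1,\dots,s_n)$ is any word, reduced or not. Subwords define closed subvarieties, and those of length one will be called the \emph{axes}. The variety $Z_{\bw s}=Z_\bw\tw C_s$ is a $\PP^1$-bundle over $Z_\bw$ with a section. The complement $\Th_{\bw,s}$ of the section is a $B$-equivariant torsor under the line bundle $\Kh_s=m^*L_{\alpha_s}$.

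\subsection{}
We begin with the constraint on the Cartan matrix.

\begin{propn}\label{nec}
The Cartan matrix satisfies \eqref{star}.
\end{propn}

\begin{proof}
Put $a=-a_{st}\geq0$ and $b=-a_{ts}$. We may assume $b>0$. Put $q=|b|_p^{-1}$; we must show $aq\geq1$. If $\alpha_s$ and $\alpha_t$ are proportional, then $ab=4$ and $aq$ is a positive integer. So assume that they are linearly independent.

The torsor $\Th_{s,t}$ under $\oh(a)$ over $C_s$ has a $T$-invariant section. Removing it from $Z_{st}$ leaves the total space of $\oh(-a)$. This is covered by two $T$-stable planes $V_0\ni e$ and $V_1$, with coordinates $(x,y)$ and $(x',y')$ related by $x=1/x'$ and $y=x'^ay'$. The functions $x$ and $y$ have weights $\alpha_s$ and $\alpha_t$. Choose $T$-eigenvectors $\kappa_i$ generating $\Kh_s$ on $V_i$, with $\kappa_0=x^2\kappa_1$, and $T$-invariant sections $\tau_i$ of $\Th_{st,s}$ over $V_i$. Since $\kappa_0$ has weight $\alpha_s$, we have
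\[
\tau_1-\tau_0=c\,x^{-1}\kappa_0,\qquad c\in k .
\]
Here $c\neq0$: over the curve $y=0$ the torsor is the complement of the diagonal in $C_s\times C_s$, which has no section.

Let $S=(\ker\alpha_t)^0$. By prop. \ref{curve} for $G_S$, some $u\in U^S$ acts non-trivially on $C_t$. As $u$ is unipotent and commutes with $S$, it acts trivially on $C_s$ and translates $1/y$ by an $S$-invariant function of $x$. Thus $u^*x=x$ and $u^*(1/y)=1/y+\varepsilon$ with $\varepsilon\in k^\times$. The divisor of $\kappa_0$ on $Z_{st}$ is $b\{y=\infty\}-2\{x=\infty\}$, where $\{y=\infty\}$ denotes the removed section. Hence $u^*\kappa_0=(1+\varepsilon y)^b\kappa_0$. Moreover $u^*\tau_0=\tau_0$, because no non-zero function regular at $e$ has $S$-weight $-\alpha_s$. It follows that
\[
u^*\tau_1-\tau_1=c\,\frac{(1+\varepsilon x'^ay')^b-1}{x'}\,\kappa_1 .
\]
The left side is regular at the $u$-fixed point $x'=y'=0$. The numerator on the right vanishes to order exactly $aq$ along $x'=0$. So $aq\geq1$.
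\end{proof}

\subsection{}\label{exist}
Conversely, let $A$ be a matrix as in th. \ref{B}, indexed by a finite set $\Sigma$. We construct a group for $p>1$. If $A$ is integral, in particular if $p=1$, the same construction can be run with $I=\Sigma$ and $\varphi=1$. It then yields the usual Kac--Moody flag variety, embedded by means of the fundamental representations.

We first find finitely supported functions $\mu_{st}:\ZZ\to\NN$, for $s\neq t$, with
\[
-a_{st}=\sum_n\mu_{st}(n)p^n,\qquad \mu_{st}(n)\neq0\iff\mu_{ts}(-n)\neq0 .
\]
By \eqref{star}, $a=-a_{st}$ and $b=-a_{ts}$ vanish simultaneously. Suppose that they are non-zero, of $p$-adic valuations $i$ and $j$. If $i+j\geq0$, take $\mu_{st}(i)=ap^{-i}$ and $\mu_{ts}(-i)=bp^i$. If $i+j<0$, take
\[
\mu_{st}(-j)=\mu_{ts}(-i)=1,\qquad\mu_{st}(i)=(a-p^{-j})p^{-i},\qquad\mu_{ts}(j)=(b-p^{-i})p^{-j}.
\]
The last two numbers are integers prime to $p$, and they are non-negative by \eqref{star}. All other values are set to zero.

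Let $I=\Sigma\times\ZZ$. Define a generalized Cartan matrix $\widehat A$ on $I$ by $\widehat a_{(s,i),(t,j)}=-\mu_{st}(i-j)$ for $s\neq t$, and $\widehat a_{(s,i),(s,j)}=2\delta_{ij}$. Every node has finitely many neighbours. For $\iota\in I$, let $V_\iota$ be the integrable module with fundamental highest weight indexed by $\iota$, taken over $k$ by means of its Kostant $\ZZ$-form. Let $v_\iota$ be its highest vector, and $V=\bigoplus V_\iota$.

A finite subset $J\subset I$ has a positive pro-unipotent Kac--Moody group $\widehat U_J$, cf. \cite{Ma89} or \cite[8.5--8.7]{Mar18}. It acts locally finitely on integrable highest weight modules. For any set of pairwise orthogonal nodes, it is the semidirect product of their root groups and of a subgroup normalized by their copies of $\SL_2$. Deleting nodes defines retractions between the $\widehat U_J$, and their limit acts locally finitely on $V$. Let $\widehat U$ be its image, a closed subgroup scheme of the ind-affine group $\Aut(V)$. For $s\in\Sigma$, the copies of $\SL_2$ attached to the nodes $(s,j)$ commute, and each vector is fixed by almost all of them. Their product therefore acts on $V$. By the case of finite $J$, it normalizes the second factor in $\widehat U=(\prod_j\GG_a)\ltimes\widehat U^s$. Finally, let $\widehat T=\GG_m^I\times\GG_m^I$, where $(c,d)$ acts by $c_\iota d^{-\beta}$ on the weight space of $V_\iota$ lying $\beta\in\NN I$ below $v_\iota$.

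Let $\varphi$ be the automorphism of $\Aut(V)$ which composes the shift $j\mapsto j+1$ with the Frobenius. Put
\[
T=\widehat T^\varphi\cong\GG_m^\Sigma\times\GG_m^\Sigma,\qquad U=\widehat U^\varphi,\qquad B=TU .
\]
The cocharacter given by $c=1$ and $d_{(s,j)}=z^{p^j}$ contracts $U$ to the identity. So all $T$-stable subquotients of $U$ are connected, and $B$ is pro-algebraic. Let $\rho_s:\SL_2\to\Aut(V)^\varphi$ be the homomorphism whose component at $(s,j)$ is the $j$-th power of Frobenius. Then $P_s=\rho_s(\SL_2)\,T\,(\widehat U^s)^\varphi$ is a closed subgroup scheme containing $B$, with $P_s/B\cong\PP^1$. Its root is $\alpha_s=d_{(s,0)}$, and for $s\neq t$
\[
\langle\alpha_t,\alpha_s^\vee\rangle=\sum_jp^j\,\widehat a_{(s,j),(t,0)}=a_{st}.
\]

\begin{proof}[End of the proof of th. \ref{B}]
Let $E_\bw=P_{s_1}\times^B\dots\times^BP_{s_n}$, a $B$-torsor over the projective variety $Z_\bw=E_\bw/B$. It embeds as a closed subscheme of $Z_\bw\times\Aut(V)$. So its image $G_\bw$ in $\Aut(V)$ is closed, hence affine. The union $G$ of the $G_\bw$ is a connected ind-affine group. We show that $G/B$ is ind-projective.

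Let $N$ be generated by $T(k)$ and the images $\dot s$ under the $\rho_s$ of the standard Weyl element. An element $n\in N$ permutes the real roots of $\widehat A$ and commutes with the shift. So the roots $n\alpha_{(s,j)}$, $j\in\ZZ$, all have the same sign, and $n$ conjugates one of the two root groups of $\rho_s(\SL_2)$ into $U$. It follows that $nP_s\subset BnB\cup Bn\dot sB$, and that $G(k)=BNB$.

Suppose that $n$ fixes the lines $kv_{(s,0)}$. Being $\varphi$-invariant, it fixes all the lines $kv_\iota$. Then it acts trivially on the coroots of $\widehat A$, hence on its real roots. So it rescales the $v_\iota$ and the Chevalley generators, and lies in $\widehat T^\varphi=T$. Thus $B$ is the stabilizer in $G$ of the point $([v_{(s,0)}])_s$ of $\prod_s\PP(V_{(s,0)})$. The same holds over every algebraically closed extension of $k$.

Let $Y_\bw$ be the image of $Z_\bw$ in this product, a projective variety. We have shown that $G_\bw\times_{Y_\bw}Z_\bw=E_\bw$. So $G_\bw\to Y_\bw$ becomes a $B$-torsor after a proper surjective base change. On perfect schemes, vector bundles and their cohomology satisfy descent for such maps, by B. Bhatt and P. Scholze \cite[th. 4.1]{BS17}. Hence so do torsors under $B$, and $G_\bw\to Y_\bw$ is a $B$-torsor. (For $p=1$ this is part of the construction of Kac--Moody groups as ind-schemes \cite{Ma89}, the $Y_\bw$ being replaced by their normalizations.) Thus $G/B=\bigcup Y_\bw$. The $P_s$ are distinct minimal parabolic subgroups which generate $G(k)$, so by th. \ref{A} there are no others containing $B$. The Cartan matrix of $G$ is therefore $A$.
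\end{proof}

\subsection{}
Let now $G$ and $G'$ have the same Cartan matrix; objects attached to $G'$ carry a prime. Call a family of isomorphisms $\phi_\bw:Z_\bw\to Z'_\bw$ \emph{compatible} if it commutes with the inclusions of subwords and with the projections $Z_{\bw s}\to Z_\bw$.

\begin{lem}\label{descend}
A compatible family induces an isomorphism of flag varieties.
\end{lem}

\begin{proof}
The image of $Z_\bw$ is a Schubert variety $X_u$. The fibres of $X_u\tw C_s\to X$ are intersections of $X_u$ with $s$-lines, so they are connected by prop. \ref{bruhat}. By induction, $m:Z_\bw\to X_u$ has connected fibres. Two points therefore have the same image exactly when they are joined by a chain of contracted curves.

As $X_u$ is projective, a curve is contracted exactly when its class maps to zero in the $l$-adic homology $H_2(X_u)$, where $l\neq p$ is a prime. The axes form a basis of $H_2(Z_\bw)$. The classes of the $C_s\subset X_u$ are linearly independent, because the $O_w$ pave $X_u$ by affine spaces. So the kernel of $m_*$ is spanned by the differences of axes bearing the same letter, and $\phi_\bw$ carries the fibres of $m$ onto those of $m'$.

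The image of $Z_\bw$ in $X\times X'$ thus maps properly and bijectively onto both $m(Z_\bw)$ and $m'(Z'_\bw)$. These two maps are universal homeomorphisms. By compatibility they glue as $\bw$ varies, and the resulting bijection preserves the $s$-lines.
\end{proof}

For $s\in\Sigma$, let $Z^s_\bw\subset Z_\bw$ correspond to the subword of all letters equal to $s$. Partial products identify it with a power of $C_s$.

\begin{lem}\label{rigid}
Let $\omega$ be a cocharacter of $T$ with $\langle\alpha_s,\omega\rangle=0$ and $\langle\alpha_t,\omega\rangle>0$ for all letters $t\neq s$ of $\bw$. Let $\Th$ be an $\omega$-equivariant $\Kh_s$-torsor on $Z_\bw$. Then every invariant section of $\Th$ over $Z^s_\bw$ extends uniquely to an invariant section over $Z_\bw$.
\end{lem}

\begin{proof}
We may work on a smooth model, which does not affect the signs of weights. The $T$-fixed points of $Z_\bw$ are the galleries $1=u_0,u_1,\dots,u_n=u$ with $u_i\in\{u_{i-1},u_{i-1}s_i\}$. At such a point the tangent weights are the $-u_i\alpha_{s_i}$, and $\Kh_s$ has weight $u\alpha_s$.

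We claim that if $\langle u\alpha_s,\omega\rangle<0$, then at least two tangent weights are positive on $\omega$. By th. \ref{A}, the usual theory of positive roots applies in the free module on the $\alpha_t$, cf. \cite[prop. 4.2.5]{BB05}. So $u=vs$ with $\ell(v)<\ell(u)$, and $v\notin\{1,s\}$. A reduced word for $v$ begins with $t$ or with $st$, for some $t\neq s$. Thus two distinct walls separate $1$ from $u$ and have a positive root which is positive on $\omega$: one has the root $v\alpha_s$, the other $\alpha_t$ or $s\alpha_t$. The gallery crosses each of them away from $1$ at some step $i$. The tangent weight at that step is $u_{i-1}\alpha_{s_i}$, a positive multiple of the root in question. This proves the claim.

Consider the Bia\l{}ynicki-Birula decomposition defined by the limits of $\omega(z)$ as $z\to\infty$. The codimension of a stratum is the number of positive tangent weights along its fixed component, and the functions on a stratum have non-negative weights. The open stratum $\Omega$ is attracted to the fixed component $Z^s_\bw$. The retraction $\Omega\to Z_\bw^s$ is affine, and the invariant part of the direct image of $\Kh_s$ is $\Kh_s|_{Z^s_\bw}$. Hence the section extends uniquely to $\Omega$.

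We now add the other strata one at a time, keeping the union open. The section extends across those of codimension at least two, by normality. Let $D$ be a stratum of codimension one, with normal bundle $\mathcal N$. A pole of order $j>0$ along $D$ would give a non-zero invariant section of $\Kh_s\otimes\mathcal N^j$ on $D$. But along the fixed component $\mathcal N$ has positive weight, and $\Kh_s$ has non-negative weight by the claim. So all sections have positive weights, and there is no pole.
\end{proof}

\begin{proof}[Proof of th. \ref{C} when $A$ has no affine component]
The group $T_0=\bigoplus_{s\in\Sigma}\GG_m$ acts on $X$ and $X'$ through the coroots, and $\alpha_s$ and $\alpha'_s$ agree on it. For all $\bw$ and $s$, it has a cocharacter $\omega$ as in lem. \ref{rigid}. Otherwise the theorem of the alternative would give a relation $c_s\alpha_s+\sum_{t\neq s}c_t\alpha_t=0$ on $T_0$, with the $c_t$ for $t\neq s$ non-negative and not all zero. Pairing with $\alpha_s^\vee$ gives $c_s\geq0$, against the hypothesis.

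Fix $T_0$-equivariant isomorphisms $\phi_s:C_s\to C'_s$ preserving the base points. We construct by induction a compatible family of $T_0$-equivariant isomorphisms $\phi_\bw$, restricting to a power of $\phi_s$ on each $Z^s_\bw$. Suppose that $\phi_\bw$ is given. Over $Z_\bw^s$, the next power of $\phi_s$ identifies $\Th_{\bw,s}$ with $\phi_\bw^*\Th'_{\bw,s}$, and accordingly $\Kh_s$ with $\phi_\bw^*\Kh'_s$. These two line bundles have the same degrees on the axes of $Z_\bw$ and the same weight at the base point. So their identification extends, uniquely and equivariantly, to $Z_\bw$.

The isomorphisms between the two torsors now form an equivariant $\Kh_s$-torsor, with an invariant section over $Z^s_\bw$. By lem. \ref{rigid} it extends to a unique $\omega$-invariant section, which defines $\phi_{\bw s}$. Uniqueness shows that $\phi_{\bw s}$ is $T_0$-equivariant and that it restricts to $\phi_{\mathbf vs}$ for every subword $\mathbf v$ of $\bw$. The other subwords lie in the section $Z_\bw$, where there is nothing to check. We conclude by lem. \ref{descend}.
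\end{proof}

\subsection{}
It remains to treat affine components when $p=1$. Let $J$ be a connected component of $\Sigma$, $u\in W_J$ and $v\in W_{\Sigma\setminus J}$. Both $X_u\tw X_v$ and $X_v\tw X_u$ map bijectively onto $X_{uv}$, and their projections to $X_u$ and $X_v$ induce the product decomposition of the building. So $X$ is, up to universal homeomorphism, the restricted product of the flag varieties of the components. We may therefore assume that $A$ is indecomposable and affine.

Then $W$ is an irreducible affine Weyl group. The restrictions of the roots to $T_0$ are the gradients of the affine roots, and they span a Euclidean space, cf. \cite[ch. 6]{Kac90}. Choose a node $o\in\Sigma$ with $|\alpha_o|$ maximal. Let $R\subset B$ be the kernel of the action on $X$, and let $\mathfrak b\subset\mathfrak p_s$ be the Lie algebras of $B/R\subset P_s/R$.

\begin{lem}\label{bound}
If $\nu$ lies in the span of the roots and is a weight of $T_0$ on $\mathfrak p_s$, then $|\nu|\leq|\alpha_o|$.
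\end{lem}

\begin{proof}
We may assume that $\nu$ is the weight of a non-zero $\xi\in\mathfrak b$. Then $\xi$ acts non-trivially on some Schubert variety. As the proper parabolic subgroups of $W$ are finite, this variety lies in $X_w$ for all $w$ of large length. For such $w$, $\xi$ induces a non-zero vector field on $O_w$.

The tangent weights of $O_w$ at $w$ are the gradients of the affine roots which are positive on the fundamental alcove and negative on its translate by $w$. Take a generic vector $v$ in a Weyl chamber whose closure contains $\nu$, and choose the alcove of $w$ far along a ray of direction $-v$ issuing from the fundamental alcove. Then all these weights $\beta$ satisfy $(\beta,\nu)\geq0$. A Taylor expansion of $\xi$ at $w$ shows that $\nu=\beta-\sum\beta_i$ for such weights. Hence $|\nu|^2\leq(\beta,\nu)\leq|\alpha_o||\nu|$.
\end{proof}

\begin{proof}[End of the proof of th. \ref{C}]
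A Levi subgroup of $P_{\Sigma\setminus\{o\}}/R$ containing the image of $T$ provides Chevalley generators $e_s,f_s$ for $s\neq o$. One of $P_o/R$ provides $e_o,f_o$. For $s\neq o$, the brackets $[e_o,f_s]$ and $[e_s,f_o]$ have weights $\pm(\alpha_o-\alpha_s)$. These have norm greater than $|\alpha_o|$, since $(\alpha_o,\alpha_s)\leq0$. So the brackets vanish by lem. \ref{bound}. The Serre relations between the $e_s$ follow from the representation theory of $\mathfrak{sl}_2$, applied in the finite-dimensional quotients of the $\mathfrak p_s$.

Let $\mathfrak b^A\subset\mathfrak p^A_s$ be the Borel and minimal parabolic subalgebras of the derived Kac--Moody algebra defined by the Chevalley--Serre relations. We obtain a homomorphism $\mathfrak b^A\to\mathfrak b$. It extends to $\mathfrak p^A_s\to\mathfrak p_s$, as compatibility with $\mathrm{ad}\,f_s$ can be checked on generators. Since $U/(U\cap R)$ is pro-unipotent, these maps extend to the completions. They integrate to homomorphisms $P^A_s\to P_s/R$ from the corresponding pro-algebraic groups with maximal torus $T_0$, cf. \cite[6.1]{Ku02}. These agree on $B^A$ and induce isomorphisms $P_s^A/B^A\to C_s$. So they identify the $Z_\bw$, compatibly, with the varieties $P^A_{s_1}\times^{B^A}\dots\times^{B^A}P^A_{s_n}/B^A$. The same holds for the $Z'_\bw$, and lem. \ref{descend} applies.
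\end{proof}

\section{Applications to Kac--Moody groups and affine Grassmannians}\label{s5}
We end by locating the two classical infinite-dimensional families inside the classification.

\subsection{}
The definition of a quasi-reductive Tate group also makes sense for ordinary ind-schemes, with the $H_i$ smooth. Our results then apply to the reduction if $p=1$, and to the perfection if $p>1$.

\begin{cor}\label{KM}
Let $G$ be an ordinary connected quasi-reductive Tate group. Then $A$ can be normalized to be a generalized Cartan matrix. Suppose that $p=1$ or that $A$ has no affine component. If $\Sigma$ is finite, then $G/B$ is, up to universal homeomorphisms, the Kac--Moody flag variety of $A$. If $\Sigma$ is infinite, it is in the same sense an increasing union of Kac--Moody flag varieties.
\end{cor}

\begin{proof}
The reduced preimage of $C_s$ in $G$ is an ordinary group scheme. Its reductive quotient has the ordinary torus $T$ as a maximal torus. So $\alpha_s$ and $\alpha^\vee_s$ can be chosen integral on $T$, and prop. \ref{nec} gives the first assertion. For finite $\Sigma$, apply th. \ref{C} to $G$ and the Kac--Moody group of $A$. In general, apply this to the $P_J$, where $J$ runs through the finite subsets of $\Sigma$. When $A$ has no affine component, those $J$ with no affine component are cofinal, since a connected diagram properly containing an affine one is not affine.
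\end{proof}

\subsection{}
Let $K$ be a complete discretely valued field with residue field $k$. By \cite[th. 1.3]{Lou22}, the loop group of every quasi-reductive $K$-group is a quasi-reductive Tate group. For $p>1$, the loop groups of $\SL_3$ over $k((t))$ and over the fraction field of the Witt vectors of $k$ have the same Cartan matrix. Their buildings are not isomorphic, because the projective planes at infinity are defined over fields of different characteristics. So the hypothesis of th. \ref{C} is needed. We can summarize the situation as follows.

\begin{cor}\label{last}
Let $G$ be a connected quasi-reductive Tate group whose Cartan matrix $A$ is finite and indecomposable. Then at least one of the following holds.
\begin{enumerate}
\item The flag variety of $G$ is isomorphic to the one constructed from $A$ in \ref{exist}.
\item We have $p>1$, the matrix $A$ is affine, and the building of $G$ is Euclidean. If $|\Sigma|\geq4$, it is the Bruhat--Tits building of a valued root datum.
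\end{enumerate}
\end{cor}

\begin{proof}
By ths. \ref{B} and \ref{C}, (1) holds unless $p>1$ and $A$ is affine. In that case $W$ is an irreducible affine Weyl group, by th. \ref{A} and E. B. Vinberg's description of the real Cartan matrices of zero type \cite{Vi71}. The last assertion is the theorem of J. Tits \cite{Ti86} that every thick irreducible affine building of rank at least four comes from a valued root datum.
\end{proof}

\end{document}
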